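# Strong solutions for the Langevin dynamics of the planar Edwards polymer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a stochastic heat equation for a string in $\mathbb R^d$, $d\le 2$, whose points repel each other through the gradient of a Dirac mass. This is the Langevin dynamics of the Edwards polymer measure. We prove pathwise uniqueness in a natural class of solutions and global strong existence for almost every initial configuration. The mollified equations converge in probability, without counterterms. The proofs rest on a stability estimate in which the interaction kernel is measured almost one derivative below its own regularity, following an idea of Galeati, Harang and Mayorcas.

**Contents.** 1. Introduction · 2. Main results · 3. Strings with singular self-interaction · 4. Proofs of the main results · Appendix A. Some useful lemmas

## 1. Introduction

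This paper is devoted to the equation
$$\partial_tu_t(x)=\tfrac12\partial_x^2u_t(x)-g\int_0^1\nabla\delta\big(u_t(x)-u_t(y)\big)\,dy+\dot W_t(x),\qquad x\in[0,1],\tag{1.1}$$
with Neumann boundary conditions. Here $u$ takes values in $\mathbb R^d$, $g>0$, $\delta$ is the Dirac mass on $\mathbb R^d$ and $\dot W$ is space-time white noise. Our main interest is the case $d=2$.

Equation (1.1) describes a Rouse chain with excluded volume, a basic model of polymer dynamics [12]. Its formal equilibrium is the Edwards measure [13],
$$\nu(da)\propto\exp\Big(-g\iint\delta\big(a(x)-a(y)\big)\,dx\,dy\Big)\,\mathbb W(da),$$
where $\mathbb W$ is Wiener measure. For $d=2$ the exponent is infinite, and $\nu$ was constructed by Varadhan [20] through a renormalization. The case $d=3$ is due to Westwater [21].

Much less is known about the dynamics. Random strings with regular potentials go back to Funaki [14]. Diffusions preserving $\nu$ were built from Dirichlet forms by Albeverio, Hu, Röckner and Zhou [1] for $d=2$, and by Albeverio, Kusuoka, Liang and Nakashima [2] for $d=3$. These are the closest earlier works. They produce a process in law, and do not solve an equation driven by a given noise. As pointed out in [2], there is no integration by parts formula for $\nu$ even in the plane. To our knowledge, strong existence, pathwise uniqueness and convergence of the mollified dynamics have remained open for (1.1).

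The literature on regularization by noise does not cover (1.1) either.

1. For scalar equations with a fixed local drift $b(u)$, strong well-posedness is known for integrable $b$ [16], and for finite measures and $b\in B^\alpha_{\infty,\infty}$ with $\alpha>-1$ [4]. Uniqueness in law is known for $\alpha>-3/2$ [6]. In the plane, $\nabla\delta$ only belongs to $B^{-3}_{\infty,\infty}$. Integration in $y$ improves its regularity to just below $-1$, but the resulting field is random and depends on the solution.
2. Results for nonlocal drifts in Hilbert spaces, such as [3, 9], require the drift to be a function of the state.

Moreover, for distributional drifts pathwise uniqueness can fail even when uniqueness in law holds [17].

Our starting point is that (1.1) is a distribution dependent equation. Let $\mu_t$ be the image of Lebesgue measure under $u_t$ and let $K=-g\nabla\delta$. Then (1.1) reads
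$$\partial_tu_t=\tfrac12\partial_x^2u_t+(K*\mu_t)(u_t)+\dot W_t.\tag{1.2}$$
Galeati, Harang and Mayorcas [15] solved finite-dimensional equations of this kind, with $\mu_t$ the law of the solution, by combining two ingredients.

1. The map $\mu\mapsto K*\mu$ need only be *bounded* in a strong norm. It is *Lipschitz*, for a transport distance, in a norm with one derivative less [15, Lemmas A.7–A.8].
2. The noise averages the drift, as in [7], so the solution is Lipschitz in the drift for that weaker norm [15, Theorem 3.13].

We follow this plan. As in [15, Proposition 5.4], uniqueness is proved among solutions whose measures $\mu_t$ do not concentrate. The first ingredient carries over (Lemma 3.1). The second is obtained in [15] by a Girsanov transform that removes the drift, and no such transform is available here.

Here is the difficulty, described heuristically and up to logarithms. The part of the drift at frequency $N$ has size $N$ and Lipschitz constant $N^2$, and the noise averages it out in time $N^{-4}$. To use this averaging one compares $u$ with the Gaussian process obtained by switching the drift off during that time, in the spirit of [11, 18, 4]. The error has size $N^{-1}$, which is summable over dyadic $N$. Its Lipschitz constant is of order one, which is not.

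The new step is to observe that this error is close to an explicit functional of the recent past. We switch the drift off a second time, over the much longer lag $N^{-5/3}$, and compare the conditional expectations of that functional by the Cameron–Martin formula. This comparison uses the size of the functional instead of its Lipschitz constant. The outcome is the stability estimate of Theorem 2.5. Global solutions are then obtained from the invariant measure, as in [5, 8].

Two problems are left open: the case $d=3$, and existence for every initial configuration rather than almost every one.

Section 2 states the results. Section 3 contains the averaging and stability estimates, and Section 4 constructs the solution. Appendix A proves two classical facts on Brownian motion in the form we need.

### 1.1. Notations, conventions and standard facts

Throughout, $d\in\{1,2\}$ and $T<\infty$ is arbitrary. Times lie in $[0,T]$, and $h$ stands for $t-s$. We write $\|\cdot\|_q$ for the norm of $L^q=L^q([0,1];\mathbb R^d)$ and $\|\cdot\|_{L^p_\Omega}$ for moments. We set $|||X|||=\mathbb E[\|X\|_2^2]^{1/2}$. Constants in $\lesssim$ may depend on $T$, $g$ and the exponents involved. The *shape* of a path $a$ is $a-a(0)$.

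**Heat semigroup and noise.** Let $P_t$ be the Neumann semigroup of $\frac12\partial_x^2$, with kernel $p_t$. It contracts every $L^q$. For $q\in\{2,\infty\}$ and $\alpha\in(0,1]$,
$$\|\partial_xP_t\|_{q\to q}+\|\partial_yp_t(x,\cdot)\|_1\lesssim t^{-1/2},\qquad\|p_t(x,\cdot)\|_2\lesssim t^{-1/4},\qquad\|P_tf-f\|_\infty\lesssim t^{\alpha/2}|f|_{C^\alpha},\tag{1.3}$$
where $|f|_{C^\alpha}$ is the Hölder seminorm.

The filtration $(\mathcal F_t)$ satisfies the usual conditions, and $\mathbb E_t=\mathbb E[\,\cdot\,|\mathcal F_t]$. The noise $W$ is a cylindrical $\mathcal F_t$-Wiener process on $L^2$. Set $V_{s,t}=\int_s^tP_{t-r}\,dW_r$. For $\gamma<1/4$, the variable $\sup_{s<t}h^{-\gamma}\|V_{s,t}\|_\infty$ has all moments. For an adapted process $u$, continuous in $(t,x)$, we put
$$\psi_{s,t}=u_t-P_{t-s}u_s-V_{s,t},\qquad\text{so that}\qquad\psi_{s,t}=P_{t-r}\psi_{s,r}+\psi_{r,t}.\tag{1.4}$$

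**Frequencies.** The letters $N,N'$ range over $\{1,2,4,\dots\}$. We write $K_N$ for the Littlewood–Paley blocks of $K$, defined by radial multipliers. For $N\ge2$ the Fourier transform of $K_N$ is supported in $N/2\le|\xi|\le2N$. Let
$$\rho_N(z)=N^d(1+N|z|)^{-4},\qquad m_N(a)=\sup_{z\in\mathbb R^d}\int_0^1\rho_N(z-a(y))\,dy .$$
Thus $m_N(a)$ is the largest density of the string $a$ at scale $1/N$. We have
$$\rho_N(z+z')\le(1+N|z'|)^4\rho_N(z),\qquad m_N(a+f)\le(1+N\|f\|_\infty)^4m_N(a).\tag{1.5}$$

**The Edwards measure.** Fix an even Schwartz function $\varphi\ge0$ with integral one. For $\varepsilon\in(0,1]$ set
$$\delta_\varepsilon=\varepsilon^{-d}\varphi(\cdot/\varepsilon),\qquad L_\varepsilon(a)=\iint\delta_\varepsilon(a(x)-a(y))\,dx\,dy,\qquad\nu_\varepsilon\propto e^{-gL_\varepsilon}\,\mathbb W .$$
By Lemma A.2, $\nu_\varepsilon$ converges in total variation to a measure $\nu$ that is equivalent to $\mathbb W$ and does not depend on $\varphi$.

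## 2. Main results

We first specify the kernels and the processes for which (1.2) will be given a meaning.

**Definition 2.1.** For $\beta\in\mathbb R$, let $\mathcal K^\beta$ be the space of odd $\mathbb R^d$-valued tempered distributions $K$ on $\mathbb R^d$ such that
$$\|K\|_{\mathcal K^\beta}=\sup_N\max_{0\le k\le3}\sup_z\frac{|\nabla^kK_N(z)|}{N^{k-\beta}\rho_N(z)}<\infty .$$
For such $K$ we set
$$F^K_N(a)(x)=\int_0^1K_N(a(x)-a(y))\,dy,\qquad J^K_N(u)_{s,t}=\int_s^tP_{t-r}F^K_N(u_r)\,dr .$$

**Definition 2.2.** An adapted continuous process $u$ is *admissible* if, for every $\eta\in(0,1/10)$, the variable
$$\mathcal A_\eta(u)=1+\sup_{t,N}N^{-\eta}m_N(u_t)+\sup_{s<t}h^{-3/4+\eta}\|\psi_{s,t}\|_\infty$$
has all moments. A family is *uniformly admissible* if each of these moments is bounded over the family.

**Definition 2.3.** A *solution* of (1.2) with $K\in\mathcal K^{-1}$ is an admissible process such that, almost surely, $\psi_{0,t}=\sum_NJ^K_N(u)_{0,t}$ for all $t$.

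The series converges absolutely in $L^\infty$ for every admissible process, by Corollary 3.5. Our first result solves (1.1).

**Theorem 2.4.** *Let $d\in\{1,2\}$ and $g>0$. Let $u_0$ be $\mathcal F_0$-measurable, with shape distributed according to $\nu$.*

i. *Equation (1.1) has a solution $u$ adapted to the completed filtration of $(u_0,W)$. Every solution with the same $u_0$ and $W$ coincides with it.*

ii. *Let $u^\varepsilon$ be the mild solution of (1.1) with $\delta_\varepsilon$ in place of $\delta$, started from $u_0$. Then $u^\varepsilon\to u$ in probability, uniformly on $[0,T]\times[0,1]$. For every $t$ and $\theta<1$, $\varepsilon^{-\theta}\|u^\varepsilon_t-u_t\|_2\to0$ in probability.*

iii. *The shape of $u_t$ is a stationary reversible Markov process with marginal law $\nu$.*

*Moreover, statement i holds with deterministic initial datum $u_0=a$ for $\mathbb W$-almost every path $a$.*

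The second result holds for arbitrary initial data. It requires no sign condition and no gradient structure.

**Theorem 2.5.** *Let $\theta\in(0,1)$. Let $u^1,u^2$ be solutions of (1.2) with kernels $K^1,K^2\in\mathcal K^{-1}$, for the same filtration and noise. For every $\alpha>0$ there are an event $\Omega'$ with $\mathbb P(\Omega')\ge1-\alpha$ and a constant $C$ such that*
$$\sup_{t\le T}|||\mathbf 1_{\Omega'}(u^1_t-u^2_t)|||\le C\Big(|||u^1_0-u^2_0|||+\|K^1-K^2\|_{\mathcal K^{-1-\theta}}\Big).\tag{2.1}$$
*The constant depends only on $\alpha,\theta,T$, a bound on $\|K^1\|_{\mathcal K^{-1}}$, and bounds on the moments of the variables $\mathcal A_\eta(u^i)$. In particular, pathwise uniqueness holds.*

**Remark 2.6.** Uniqueness is asserted only among admissible processes. The condition on $\psi$ is of the type used in [4, 6]. At a fixed time, the condition on $m_N$ is satisfied by Brownian paths (Lemma A.1).

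### 2.1. Examples

**Example 2.7.** Let $K=-g\nabla\delta$ and $K^\varepsilon=-g\nabla\delta_\varepsilon$. For $\theta\in[0,1]$,
$$\|K\|_{\mathcal K^{-1}}\lesssim1,\qquad\|K^\varepsilon-K\|_{\mathcal K^{-1-\theta}}\lesssim\varepsilon^\theta.\tag{2.2}$$
The first bound follows by scaling. For the second, rescale the $N$-th block to unit frequency. On its Fourier support, $\hat\varphi(\varepsilon N\cdot)-1$ and each of its derivatives are $O(\varepsilon N\wedge1)$.

Combining (2.2) with Corollary 3.5, an admissible process solves (1.1) exactly when
$$\psi_{0,t}=\lim_{\varepsilon\to0}\int_0^tP_{t-r}\big[(K^\varepsilon*\mu_r)(u_r)\big]\,dr\quad\text{in probability, for all }t .$$
So the notion of solution depends neither on the mollifier nor on the dyadic decomposition.

**Example 2.8.** Theorem 2.5 also covers attractive interactions ($g<0$) and the non-gradient kernel $\nabla^\perp\delta$. We make no existence claim for them.

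## 3. Strings with singular self-interaction

In Sections 3.1 and 3.2 we assume $\|K\|_{\mathcal K^{-1}}\le1$, unless stated otherwise, and omit the superscript $K$. We use only that each $K_N$ is odd, has the stated Fourier support, and satisfies $|\nabla^kK_N|\le N^{1+k}\rho_N$ for $k\le3$.

To the frequency $N$ we attach a length and a time,
$$\ell=N^{-2}\log^2N,\qquad\sigma=\sigma_N=\ell^2 .$$
We split $F_N=F_N^{\rm near}+F_N^{\rm far}$ by integrating over $|x-y|\le\ell$ and over $|x-y|>\ell$.

### 3.1. Bounds on the drift

The first lemma is our form of the measure-to-drift estimates of [15]. As there, a two-point inequality of Hajłasz type avoids any assumption on the strings lying between $a$ and $b$.

**Lemma 3.1.** *Let $G$ be $F_N$ or $F_N^{\rm far}$. Let $q\in\{2,\infty\}$ and $m=m_N(a)+m_N(b)$. Then $\|G(a)\|_\infty\le Nm_N(a)$, and*
$$\|D^kG(a)[f_1,\dots,f_k]\|_q\lesssim N^{1+k}m_N(a)\,\|f_1\|_q\prod_{j>1}\|f_j\|_\infty\qquad(k=1,2),\tag{3.1}$$
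$$\|(D^kG(a)-D^kG(b))[f_1,\dots,f_k]\|_q\lesssim N^{2+k}m\,\|a-b\|_q\prod_j\|f_j\|_\infty\qquad(k=0,1,2),\tag{3.2}$$
$$\|P_t(DG(a)-DG(b))\|_{\rm HS}\lesssim t^{-1/4}N^3m\,\|a-b\|_2.\tag{3.3}$$

*Proof.* The derivative $D^kG(a)[f_1,\dots,f_k](x)$ is the integral in $y$ of $\nabla^kK_N(a(x)-a(y))$ applied to the increments $f_j(x)-f_j(y)$. By Schur's test, the function
$$x\mapsto\int\rho_N(a(x)-a(y))\big(|f(x)|+|f(y)|\big)\,dy$$
has $L^q$ norm at most $2m_N(a)\|f\|_q$. This gives (3.1). The bound on $G(a)$ is immediate.

For $k\le2$ we have
$$|\nabla^kK_N(z)-\nabla^kK_N(z')|\lesssim N^{2+k}|z-z'|\big(\rho_N(z)+\rho_N(z')\big).$$
If $N|z-z'|\le1$, this follows from the mean value theorem and (1.5). Otherwise it follows from the triangle inequality. Schur's test now gives (3.2).

For (3.3), let $H(x,y)=\nabla K_N(a(x)-a(y))-\nabla K_N(b(x)-b(y))$, restricted to the domain of integration of $G$. It is symmetric in $(x,y)$. As above, $\bar H(y)=\int|H(x,y)|\,dx$ satisfies $\|\bar H\|_2\lesssim N^3m\|a-b\|_2$. The operator in (3.3) has integral kernel
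$$(x_0,y)\mapsto\int\big(p_t(x_0,y)-p_t(x_0,x)\big)H(x,y)\,dx .$$
By (1.3), the $L^2(dx_0)$ norm of this kernel is $\lesssim t^{-1/4}\bar H(y)$. ∎

### 3.2. Regularity of the averaged drift

We begin by showing that the noise averages out $F_N^{\rm far}$ in time $\sigma$.

**Lemma 3.2.** *Let $N\ge2$, $r\ge\sigma$ and $\bar F_N(a)=\mathbb E\,F_N^{\rm far}(a+V_{r-\sigma,r})$. Then*
$$\|\bar F_N(a)\|_\infty\lesssim N^{-2},\qquad\|\bar F_N(a)-\bar F_N(b)\|_2\lesssim N^{-2}\|a-b\|_2 .$$

*Proof.* Let $|x-y|>\ell$. The components of $V_{r-\sigma,r}(x)-V_{r-\sigma,r}(y)$ are independent Gaussians of variance $\int_0^\sigma\|p_t(x,\cdot)-p_t(y,\cdot)\|_2^2\,dt$.

Let $t\le\ell^2/16$. By Chebyshev's inequality, $p_t(x,\cdot)$ gives mass at least $3/4$ to $(x-\ell/2,x+\ell/2)$, while $p_t(y,\cdot)$ gives it mass at most $1/4$. By Cauchy–Schwarz the integrand is at least $1/(4\ell)$. So the variance is at least $\ell/64$.

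Taking the expectation therefore multiplies $\hat K_N$ by a factor at most $e^{-\log^2N/512}$. Since $|\hat K_N|\lesssim N$, the averaged kernel has $C^1$ norm $\lesssim N^4e^{-\log^2N/512}\lesssim N^{-2}$. Both bounds follow. ∎

**Lemma 3.3.** *Let $\tau>0$ and $p\ge2$. Let $Y$ be a measurable adapted process with values in a Hilbert space, such that $\mathbb E_{r-\tau}Y_r=0$. Then*
$$\Big\|\int_s^tY_r\,dr\Big\|_{L^p_\Omega}\lesssim\Big(\tau\int_s^t\|Y_r\|^2_{L^p_\Omega}\,dr\Big)^{1/2}.$$

*Proof.* Extend $Y$ by zero outside $[s,t]$ and write the integral as $\int_0^\tau\sum_jY_{r+j\tau}\,dr$. For each $r$ the summands are martingale differences. Apply the inequalities of Burkholder and Minkowski, then Cauchy–Schwarz in $r$. ∎

For $r\ge\sigma$, define
$$w_r=u_r-\psi_{r-\sigma,r}=P_\sigma u_{r-\sigma}+V_{r-\sigma,r},$$
which depends on $N$. Set $\mathfrak m_N(r)=m_N(u_r)+m_N(w_r)\mathbf 1_{r\ge\sigma}$.

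**Proposition 3.4.** *Let $u$ be adapted and continuous. Assume that*
$$\sup_{r,N}N^{-\eta}\|\mathfrak m_N(r)\|_{L^p_\Omega}<\infty\qquad\text{for all }\eta>0,\ p<\infty.\tag{3.4}$$
*Then for every $\eta\in(0,1/10)$ there is a random variable $A\ge1$ such that, for all $N$ and $s<t$,*
$$\|J_N(u)_{s,t}\|_\infty\le AN^{1+\eta}h^{1-\eta},\tag{3.5}$$
$$\|J_N(u)_{s,t}\|_\infty\le AN^{-1+\eta}h^{1/2}+AN^{2+\eta}h^{1-\eta}\sup_{r\ge\sigma}\|\psi_{r-\sigma,r}\|_\infty.\tag{3.6}$$
*All moments of $A$ are bounded in terms of the quantities (3.4).*

*Proof.* The case $N=1$ is trivial. We may also lose fixed multiples of $\eta$ in the exponents, since $\eta$ is arbitrary.

By (3.4), the variable $A_0=\sup_NN^{-\eta}\|\mathfrak m_N\|_{L^{1/\eta}(0,T)}$ has all moments. Hölder's inequality gives $\int_s^t\mathfrak m_N\le A_0N^\eta h^{1-\eta}$, and (3.5) follows from Lemma 3.1.

We turn to (3.6). The times $r\le\sigma$ contribute at most
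$$A_0N^{1+\eta}(h\wedge\sigma)^{1-\eta}\lesssim A_0N^{-1+6\eta}h^{1/2}.$$
For $r\ge\sigma$ write
$$F_N(u_r)=F_N^{\rm near}(u_r)+\big(F_N^{\rm far}(u_r)-F_N^{\rm far}(w_r)\big)+\bar F_N(P_\sigma u_{r-\sigma})+f_r,$$
where $f_r=F_N^{\rm far}(w_r)-\mathbb E_{r-\sigma}F_N^{\rm far}(w_r)$.

Since $K_N$ is odd, for every test function $\phi$,
$$\int F_N^{\rm near}(a)\cdot\phi=\frac12\iint_{|x-y|\le\ell}K_N(a(x)-a(y))\cdot(\phi(x)-\phi(y))\,dx\,dy.\tag{3.7}$$
Testing against the heat kernel gives $\|P_{t-r}F_N^{\rm near}(u_r)\|_\infty\lesssim N^3\ell^2(t-r)^{-1/2}$. So the first term contributes $\lesssim N^{-1+\eta}h^{1/2}$. By (3.2), the second term produces the last term of (3.6). By Lemma 3.2, the third contributes $\lesssim N^{-2}h$.

It remains to bound $Y(s,t,x)=\int_s^tP_{t-r}f_r(x)\,dr$, where $f_r=0$ for $r<\sigma$. Lemma 3.3 and (3.4) give
$$\|Y(s,t,x)\|_{L^p_\Omega}\lesssim N^{1+\eta}(\sigma h)^{1/2}\lesssim N^{-1+2\eta}h^{1/2}.$$
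We also have the deterministic bound $\|f_r\|_\infty\lesssim N^3$. It gives $|Y|\lesssim N^{-1}h^{1/2}$ when $h\le N^{-8}$. By (1.3), it also shows that $Y$ is $\frac12$-Hölder in $(s,t,x)$ with constant $\lesssim N^3$.

For $h>N^{-8}$ we may therefore move $(s,t,x)$ to a grid of mesh $N^{-16}$, with error $\lesssim N^{-5}\le N^{-1}h^{1/2}$. The grid has $O(N^{48})$ points, so
$$\big\|\sup_{s,t,x}h^{-1/2}|Y|\big\|_{L^p_\Omega}\lesssim N^{-1+2\eta+48/p}.$$
Take $p$ large, multiply by $N^{1-3\eta}$ and sum over dyadic $N$. ∎

**Corollary 3.5.** *Let $u$ be admissible, $K\in\mathcal K^\beta$ and $\eta>0$. There is a random variable $A\ge1$ such that, for all $N$ and $s<t$,*
$$\|J^K_N(u)_{s,t}\|_\infty\le A\,\|K\|_{\mathcal K^\beta}\,N^{-\beta+\eta}\min\{h,\ N^{-2}h^{1/2}\}.$$
*The moments of $A$ are bounded independently of $K$, and uniformly over uniformly admissible families.*

*Proof.* Replace each $K_N$ by $N^{1+\beta}K_N/\|K\|_{\mathcal K^\beta}$. The bound involving $h$ follows from Lemma 3.1. Admissibility and (1.5) imply (3.4). The other bound then follows from (3.6) and $\|\psi_{r-\sigma,r}\|_\infty\le\mathcal A_\eta(u)\sigma^{3/4-\eta}$, after renaming $\eta$. ∎

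### 3.3. Stability estimates

We now introduce the functional that approximates $F_N^{\rm far}(u_r)-F_N^{\rm far}(w_r)$. Set
$$M=N^{21/20},\qquad\tau=N^{-5/3},\qquad G=F_N^{\rm far},$$
and take $N$ so large that $M^2\sigma\le1$ and $2\sigma\le\tau$. For a continuous path $v$ on the time interval $[r-\sigma,r]$, define
$$\Theta_r(v)=\sum_{N'\le M}J_{N'}(v)_{r-\sigma,r},\qquad\Gamma_r(v)=G(v_r)-G\big(v_r-\Theta_r(v)\big).$$
Let $|v|_\infty$ be the supremum norm, and let $|v|_2=\|v_r\|_2+\sigma^{-1}\int_{r-\sigma}^r\|v_{r'}\|_2\,dr'$. We call $v$ *$B$-spread* if $m_{N'}(v_{r'})\le B$ for all $N'\le M$ and all $r'\in[r-\sigma,r]$.

**Lemma 3.6.** *Let $B\ge1$, let $v^1,v^2$ be $B$-spread, and let $f^1,f^2$ be continuous paths. Then*
$$\|\Gamma_r(v^i)\|_\infty\lesssim B^8N^2M\sigma,\qquad\|\Gamma_r(v^1)-\Gamma_r(v^2)\|_2\lesssim B^8N^2M^2\sigma\,|v^1-v^2|_2,\tag{3.8}$$
$$\|D\Gamma_r(v^1)f^1-D\Gamma_r(v^2)f^2\|_2\lesssim B^8N^2M^2\sigma\Big(|f^1-f^2|_2+M|v^1-v^2|_2\max_i|f^i|_\infty\Big).\tag{3.9}$$

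*Proof.* Fix a number $e>M|v^1-v^2|_2$. For a pair of functions $b=(b^1,b^2)$ put
$$\langle b\rangle=\|b^1\|_\infty+\|b^2\|_\infty+e^{-1}\|b^1-b^2\|_2 .$$
Use the same notation for pairs of paths, with $|\cdot|_\infty$ and $|\cdot|_2$. Summing Lemma 3.1 over $N'\le M$ gives
$$\langle\Theta_r(v)\rangle\lesssim BM\sigma,\qquad\langle D\Theta_r(v)f\rangle\lesssim BM^2\sigma\langle f\rangle .$$

For $\vartheta\in[0,1]$ let $a^i=v^i_r-\vartheta\Theta_r(v^i)$. Then $m_N(a^i)\lesssim B^5$ by (1.5), and $N\|a^1-a^2\|_2\lesssim Be$. Hence (3.1) and (3.2) give, for $k=1,2$,
$$\langle D^kG(a)[b_1,\dots,b_k]\rangle\lesssim B^6N^{1+k}\prod_j\langle b_j\rangle .$$
We apply this to the formulas
$$\Gamma_r(v)=\int_0^1DG(a)\Theta_r\,d\vartheta,\qquad D\Gamma_r(v)f=\int_0^1\Big(D^2G(a)[\Theta_r,\,f_r-\vartheta D\Theta_rf]+DG(a)\,D\Theta_rf\Big)\,d\vartheta .$$
We obtain $\langle\Gamma_r(v)\rangle\lesssim B^7N^2M\sigma$ and $\langle D\Gamma_r(v)f\rangle\lesssim B^8N^2M^2\sigma\langle f\rangle$. Now let $e\downarrow M|v^1-v^2|_2$. ∎

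*Proof of Theorem 2.5.* Constants may now depend on the quantities listed in the theorem, but not on $N$ or on the parameter $\lambda$ introduced below. The maps $F_N,G,\Theta_r,\Gamma_r$ are built from $K=K^1$. If a quantity $X$ is defined for both solutions, we write $[X]=X^1-X^2$.

**Step 1: localization.** Let $\Delta$ be the bracket on the right of (2.1), which we may assume finite. Put
$$\kappa=\min\{1/80,\ (1-\theta)/2\},\qquad\eta=\kappa/40 .$$
Let $Z=u^1-u^2$ and $Z_{s,t}=Z_t-P_{t-s}Z_s=[\psi_{s,t}]$. Then
$$Z_{s,t}=\sum_NI^N_{s,t}+\sum_NS^N_{s,t},\qquad I^N=[J^K_N(u)],\qquad S^N=J_N^{K^1-K^2}(u^2).$$
Corollary 3.5 gives
$$|||S^N_{s,t}|||\lesssim\Delta N^{1+\theta+\eta}\min\{h,\ N^{-2}h^{1/2}\}.\tag{3.10}$$

Let $A$ be the maximum of $\mathcal A_\eta(u^1)$, $\mathcal A_\eta(u^2)$ and the variables of Corollary 3.5 for $(u^1,K)$ and $(u^2,K)$. Let $\chi_t$ be the indicator of the event $\{\sup_{r\le t}\mathbb E_rA^{80}\le R\}$. By Doob's inequality we can fix $R$ so that $\Omega'=\{\chi_T=1\}$ has probability at least $1-\alpha$. The process $\chi$ is adapted and nonincreasing. Conditioning on $\mathcal F_r$ shows that
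$$|||\chi_rA^kX|||\le R^{1/2}|||\chi_rX|||\qquad\text{for }k\le40\text{ and }\mathcal F_r\text{-measurable }X .$$
We use this, and the bound $\chi_r\mathbb E_rA^{80}\le R$, to discard powers of $A$ without further comment.

For $\lambda\ge1$ define
$$\omega_N(h)=N^{-1+\kappa}h^{1/4}+N^{-\kappa}h^{3/4},\qquad\mathcal Z=\Delta+\sup_N\sup_{s<t}\frac{e^{-\lambda t}\,|||\chi_tI^N_{s,t}|||}{\omega_N(h)} .$$
By Corollary 3.5, $\mathcal Z<\infty$. Fix $s<t$ and set $\zeta=e^{\lambda t}\mathcal Z$. Summing over frequencies and using (3.10), we get
$$|||\chi_rZ_{r',r}|||\lesssim\zeta(r-r')^{1/4},\qquad|||\chi_rZ_r|||\lesssim\zeta\qquad(r'\le r\le t).\tag{3.11}$$
It therefore suffices to prove $\mathcal Z\le2\Delta$ for a suitable $\lambda$.

We write $\preceq$ for $\lesssim$ up to powers of $\log N$ and of $N^\eta$. In every estimate below, the hidden factor is at most $N^{20\eta}=N^{\kappa/2}$. We claim that, for large $N$,
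$$|||\chi_tI^N_{s,t}|||\preceq\zeta\big(N^{-1}h^{1/4}+N^{-2/3}h^{1/2}+N^{-2\kappa}h\big).\tag{3.12}$$

By (3.2), the times $r\le\sigma$ contribute $\preceq\zeta N^2(h\wedge\sigma)\preceq\zeta N^{-1}h^{1/4}$. For $r\ge\sigma$ we decompose, for each solution,
$$F_N(u_r)=F_N^{\rm near}(u_r)+G(w_r)+\mathcal E_r+\Gamma_r(u),\qquad\mathcal E_r=G\big(u_r-\Theta_r(u)\big)-G(w_r).$$
Steps 2–5 treat these four terms.

**Step 2: nearby points of the string.** Let $\|f\|_{(\ell)}^2=\iint_{|x-y|\le\ell}|f(x)-f(y)|^2\,dx\,dy$. Then
$$\|f\|_{(\ell)}\lesssim\ell^{1/2}\min\{\|f\|_2,\ \ell\|f'\|_2\}.$$
By (3.7), (1.3) and $\|\nabla K_N\|_\infty\lesssim N^4$,
$$\|P_{t-r}[F_N^{\rm near}(u_r)]\|_2\lesssim N^4\ell^{3/2}(t-r)^{-1/2}\|Z_r\|_{(\ell)} .$$
Write $Z_r=Z_{r-b,r}+P_bZ_{r-b}$ with $b=r\wedge N^{-8/3}$. By (3.11) and $r\ge\ell^2$,
$$|||\chi_rP_{t-r}[F_N^{\rm near}(u_r)]|||\preceq\zeta\,\frac{b^{1/4}+\ell b^{-1/2}}{(t-r)^{1/2}}\preceq\zeta\,\frac{N^{-2/3}+N^{-1}r^{-1/4}}{(t-r)^{1/2}} .$$
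Integrating in $r$ gives $\preceq\zeta(N^{-2/3}h^{1/2}+N^{-1}h^{1/4})$.

**Step 3: the Gaussian term.** We have $[w_r]=P_\sigma Z_{r-\sigma}$, and $m_N(w^i_r)\lesssim A^5N^\eta$ by (1.5). By Lemma 3.2, the conditional mean $\mathbb E_{r-\sigma}[G(w_r)]$ contributes $\lesssim\zeta N^{-2}h$.

Let $Y_r$ be $P_{t-r}[G(w_r)]$ minus its conditional mean given $\mathcal F_{r-\sigma}$. The variable $V_{r-\sigma,r}$ is independent of $\mathcal F_{r-\sigma}$, and its covariance operator is at most $\sigma\,\mathrm{Id}$. We apply the Gaussian Poincaré inequality to each coordinate of $Y_r$ and sum. By (3.3),
$$|||\chi_{r-\sigma}Y_r|||^2\le\sigma\,\mathbb E\Big(\chi_{r-\sigma}\|P_{t-r}[DG(w_r)]\|_{\rm HS}^2\Big)\preceq\zeta^2\sigma N^6(t-r)^{-1/2}.$$
Since $\chi_t\int Y_r\,dr=\chi_t\int\chi_{r-\sigma}Y_r\,dr$, Lemma 3.3 bounds the contribution of $Y$ by
$$\preceq\zeta\sigma N^3h^{1/4}\preceq\zeta N^{-1}h^{1/4}.$$

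**Step 4: the frequencies above $M$.** Let $\pi^i=\psi^i_{r-\sigma,r}-\Theta_r(u^i)$, so that
$$\mathcal E^i_r=\int_0^1DG(w^i_r+\vartheta\pi^i)\,\pi^i\,d\vartheta .$$
Both $\psi^i_{r-\sigma,r}$ and $\Theta_r(u^i)$ have supremum norm $\lesssim A/N$. Hence $m_N(w^i_r+\vartheta\pi^i)\lesssim A^5N^\eta$.

By the equations for $u^1$ and $u^2$,
$$\pi^1=\sum_{N'>M}J^K_{N'}(u^1)_{r-\sigma,r},\qquad[\pi]=\sum_{N'>M}I^{N'}_{r-\sigma,r}+\sum_{N'}S^{N'}_{r-\sigma,r}.$$
Corollary 3.5 gives $\|\pi^1\|_\infty\preceq AN^{-3-1/20}$. For $[\pi]$, we use the definition of $\mathcal Z$ in the first sum, and (3.10), split at $N'=N$, in the second:
$$|||\chi_r[\pi]|||\preceq\zeta\big(M^{-1+\kappa}\sigma^{1/4}+\sigma^{3/4}+N^{\theta-3}\big)\preceq\zeta N^{-2-2\kappa}.$$
By (3.1) and (3.2),
$$\|[\mathcal E_r]\|_2\preceq A^5\Big(N^2\|[\pi]\|_2+N^3\|\pi^1\|_\infty\big(\|Z_{r-\sigma}\|_2+\|[\pi]\|_2\big)\Big).$$
Thus $|||\chi_r[\mathcal E_r]|||\preceq\zeta N^{-2\kappa}$, and this term contributes $\preceq\zeta N^{-2\kappa}h$.

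**Step 5: the second Gaussian comparison.** We use Lemma 3.6 with $B=16A^5M^\eta$. Note that
$$N^2M\sigma\preceq N^{-19/20},\qquad N^2M^2\sigma\preceq N^{1/10}.$$
By (3.8), the times $\sigma\le r\le\tau$ contribute $\preceq\zeta N^{1/10}(h\wedge\tau)\le\zeta N^{-2/3}h^{1/2}$.

Let $r\ge\tau$ and $r_0=r-\tau$. For $r'\in[r-\sigma,r]$ put
$$f^i_{r'}=\psi^i_{r_0,r'},\qquad v^i_{r'}=u^i_{r'}-f^i_{r'}=P_{r'-r_0}u^i_{r_0}+V_{r_0,r'} .$$
We have $|f^i|_\infty\le A\tau^{3/4-\eta}\le A/M$. By (1.5), all the paths $u^i-\vartheta f^i$ with $\vartheta\in[0,1]$ are $B$-spread. We split $[\Gamma_r(u)]$ into three parts.

*The comparison error.* We have $\Gamma_r(u^i)-\Gamma_r(v^i)=\int_0^1D\Gamma_r(u^i-\vartheta f^i)f^i\,d\vartheta$ and $[f_{r'}]=Z_{r_0,r'}$. So (3.9) and (3.11) give
$$|||\chi_r[\Gamma_r(u)-\Gamma_r(v)]|||\preceq\zeta N^{1/10}\big(\tau^{1/4}+M\tau^{3/4}\big)\lesssim\zeta N^{-1/10}.$$

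*The fluctuation.* Since $|v^1-v^2|_2\le2\|Z_{r_0}\|_2$, (3.8) gives $|||\chi_{r_0}[\Gamma_r(v)]|||\preceq\zeta N^{1/10}$. As in Step 3, we apply Lemma 3.3, now with lag $\tau$. The centred term $[\Gamma_r(v)]-\mathbb E_{r_0}[\Gamma_r(v)]$ contributes
$$\preceq\zeta N^{1/10}(\tau h)^{1/2}\le\zeta N^{-2/3}h^{1/2}.$$

*The conditional mean.* Let $Q^i$ be the law of $v^i$ given $\mathcal F_{r_0}$, and define the control
$$c_{r''}=\frac2\tau\,P_{r''-r_0}Z_{r_0}\,\mathbf 1_{[r_0,\,r_0+\tau/2]}(r'').$$
Since $\sigma\le\tau/2$, for all $r'\in[r-\sigma,r]$ we have
$$v^1_{r'}-v^2_{r'}=P_{r'-r_0}Z_{r_0}=\int_{r_0}^{r'}P_{r'-r''}c_{r''}\,dr'' .$$
Thus $v^1$ is obtained from $v^2$ by shifting the white noise by $c$. The norm of $c$ in $L^2_{t,x}$ satisfies $\|c\|^2\le2\tau^{-1}\|Z_{r_0}\|_2^2$. The Cameron–Martin formula gives
$$\int\big(\sqrt{dQ^1}-\sqrt{dQ^2}\big)^2\le2\big(1-e^{-\|c\|^2/8}\big)\le\|c\|^2/4 .$$
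By Cauchy–Schwarz,
$$\|\mathbb E_{r_0}[\Gamma_r(v)]\|_2=\Big\|\int\Gamma_r\,d(Q^1-Q^2)\Big\|_2\le\frac{\|c\|}2\sum_{i=1}^2\big(\mathbb E_{r_0}\|\Gamma_r(v^i)\|_2^2\big)^{1/2}.$$
The first bound in (3.8) now yields
$$|||\chi_{r_0}\mathbb E_{r_0}[\Gamma_r(v)]|||\preceq\zeta\,\tau^{-1/2}N^{-19/20}=\zeta N^{-7/60}.$$

The comparison error and the conditional mean together contribute $\preceq\zeta N^{-1/10}h$. This completes the proof of (3.12).

**Step 6: conclusion.** By the inequality of arithmetic and geometric means, $\omega_N(h)\ge N^{-1/2}h^{1/2}$. So (3.12) implies
$$|||\chi_tI^N_{s,t}|||\lesssim N^{-\kappa/2}\,\zeta\,\omega_N(h).$$
Hence there is $N_0$, independent of $\lambda$, such that $|||\chi_tI^N_{s,t}|||\le\frac12\zeta\omega_N(h)$ for all $N\ge N_0$.

For $N<N_0$ we use (3.2) and the bound $|||\chi_rZ_r|||\lesssim e^{\lambda r}\mathcal Z$:
$$|||\chi_tI^N_{s,t}|||\lesssim N_0^3\,\mathcal Z\int_s^te^{\lambda r}\,dr\le N_0^3\,\zeta\,\lambda^{-3/4}h^{1/4}\le N_0^4\lambda^{-3/4}\,\zeta\,\omega_N(h).$$
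For large $\lambda$ we again get $|||\chi_tI^N_{s,t}|||\le\frac12\zeta\omega_N(h)$. Therefore $\mathcal Z\le\Delta+\frac12\mathcal Z$, and (2.1) follows from (3.11).

If $\Delta=0$, letting $\alpha\to0$ and using continuity gives $u^1=u^2$ almost surely. ∎

## 4. Proofs of the main results

Theorem 2.5 was proved above. To obtain Theorem 2.4 we need bounds on the mollified equations that are uniform in $\varepsilon$.

### 4.1. A priori estimates

The mollified drift is $-\frac g2DL_\varepsilon$. It is bounded and Lipschitz on $L^2$, is invariant under translations of the string, and has zero spatial mean. So the mollified equation has a unique continuous mild solution.

The mean-zero part of this solution is a gradient system, with a bounded potential whose gradient is bounded and Lipschitz. Such a system is reversible for the measure with density proportional to $e^{-gL_\varepsilon}$ with respect to the invariant Gaussian measure of the linear equation [10, Section 8.6]. That Gaussian measure is the law of a Brownian path minus its mean. Hence the shape process is reversible for $\nu_\varepsilon$.

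**Proposition 4.1.** *For $\varepsilon\in(0,1]$, let $u$ solve the mollified equation, with initial shape of law $\nu_\varepsilon$. These processes are uniformly admissible.*

*Proof.* **Step 1: fixed times.** By Lemma A.2, the densities $d\nu_\varepsilon/d\mathbb W$ are bounded in $L^2(\mathbb W)$. Stationarity and Lemma A.1 therefore give, uniformly in $\varepsilon$ and $r$,
$$\|m_N(u_r)\|_{L^p_\Omega}\lesssim N^\eta,\qquad\big\||u_r|_{C^{1/2-\eta}}\big\|_{L^p_\Omega}\lesssim1\tag{4.1}$$
for all small $\eta>0$ and all $p<\infty$.

We have $w_r-u_{r-\sigma}=(P_\sigma-1)u_{r-\sigma}+V_{r-\sigma,r}$. Its supremum norm is $\lesssim\sigma^{1/4-\eta}\lesssim N^{-1+5\eta}$ in every $L^p_\Omega$. By (1.5), condition (3.4) holds uniformly in $\varepsilon$.

**Step 2: the drift.** Let $\eta<1/30$ and $\gamma=3/4-3\eta$. By (2.2), Proposition 3.4 applies to $K^\varepsilon$, with uniform moment bounds on $A$. For $h_0>0$ set
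$$\Psi(h_0)=\sup_{0<t-s\le h_0}h^{-\gamma}\|\psi_{s,t}\|_\infty .$$
This is finite because the mollified drift is bounded.

Let $h\le h_0$. In the identity $\psi_{s,t}=\sum_NJ_N^{K^\varepsilon}(u)_{s,t}$, use (3.5) for $N\le h^{-1/4-\eta}$ and (3.6) for the other $N$. If $h_0$ is below a constant depending on $\eta$, then $\sigma_N\le h$ in the second range. Hence
$$\|\psi_{s,t}\|_\infty\lesssim Ah^\gamma+Ah^{1-\eta}\,\Psi(h_0)\sum_NN^{2+\eta}\sigma_N^\gamma .$$
The series converges because $4\gamma>2+\eta$. Thus
$$\Psi(h_0)\le CA+CAh_0^{1/4}\Psi(h_0).$$
This inequality is pathwise, so we may take $h_0=cA^{-4}$ with $c$ small. We get $\Psi(h_0)\le2CA$. Subdividing longer intervals and using (1.4) gives $\Psi(T)\lesssim A^5$.

**Step 3: all times.** Let $s_j=jN^{-5}$ and $t\in[s_j,s_{j+1}]$. By (1.3) and (1.4), $\|u_t-u_{s_j}\|_\infty\le X_j/N$, where
$$X_j=C|u_{s_j}|_{C^{2/5}}+\sup_{s<t}h^{-1/5}\big(\|V_{s,t}\|_\infty+\|\psi_{s,t}\|_\infty\big).$$
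The variables $X_j$ have uniformly bounded moments. By (1.5),
$$\sup_tm_N(u_t)\le\max_j(1+X_j)^4m_N(u_{s_j}).$$
By (4.1), the right side is $\lesssim N^{\eta+5/p}$ in $L^p_\Omega$. Since $\eta$ and $p$ are arbitrary, summing over dyadic $N$ finishes the proof. ∎

### 4.2. Proof of Theorem 2.4

**Step 1: convergence.** Let $\varepsilon_n\to0$. We enlarge $\mathcal F_0$ by independent randomness and use Lemma A.2 to choose initial data $\tilde u^n_0$ with shape of law $\nu_{\varepsilon_n}$, such that
$$\tilde u^n_0(0)=u_0(0),\qquad\mathbb P(\tilde u^n_0\ne u_0)\to0 .$$
The shapes have bounded fourth moments, so $|||\tilde u^n_0-u_0|||\to0$.

Let $\tilde u^n$ be the corresponding mollified solutions. By Proposition 4.1 they are uniformly admissible solutions of (1.2) with kernels $K^{\varepsilon_n}$. By Theorem 2.5 and (2.2), $(\tilde u^n_t)_n$ is Cauchy in probability in $L^2$ for each $t$.

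For any admissible process, the identity $\psi_{0,t}=P_{t-s}\psi_{0,s}+\psi_{s,t}$ with $s=(t-|x-y|)^+$, together with (1.3), gives
$$|\psi_{0,t}(x)-\psi_{0,t}(y)|\lesssim\mathcal A_\eta(u)|x-y|^{1/2}.$$
The same identity then gives $\|\psi_{0,t}-\psi_{0,s}\|_\infty\lesssim\mathcal A_\eta(u)h^{1/4}$. By this equicontinuity, $\tilde u^n$ converges in probability, uniformly in $(t,x)$, to some process $u$.

Since $\tilde u^n=u^{\varepsilon_n}$ on $\{\tilde u^n_0=u_0\}$, also $u^{\varepsilon_n}\to u$. In particular, $u$ is adapted to the completed filtration of $(u_0,W)$.

**Step 2: the equation.** The functional $\mathcal A_\eta$ is lower semicontinuous under uniform convergence. So $u$ is admissible, by Fatou's lemma.

For each $N$, $J_N^{K^{\varepsilon_n}}(\tilde u^n)\to J_N^K(u)$ in probability. By Corollary 3.5, the tails of the series in Definition 2.3 are small uniformly in $n$. Hence $u$ solves (1.1).

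Uniqueness follows from Theorem 2.5. It also shows that the limit does not depend on the sequence $\varepsilon_n$ or on $\varphi$. This proves i and the first part of ii.

**Step 3: the rate.** For large $n$, the event $\{\tilde u^n_0=u_0\}\in\mathcal F_0$ has probability at least $1/2$. Conditioning on it preserves the noise and at most doubles each moment.

Apply Theorem 2.5 to $u$ and $\tilde u^n$ under the conditioned measure. By (2.2), the variables $\varepsilon_n^{-\theta}\|u^{\varepsilon_n}_t-u_t\|_2$ are bounded in probability. Since $\theta<1$ and the sequence are arbitrary, ii follows.

**Step 4: the remaining claims.** Stationarity and reversibility of the shape pass to the limit from $\tilde u^n$.

For fixed $s$, the process $u_{s+\cdot}$ is a solution with noise $W_{s+\cdot}-W_s$, and its initial shape has law $\nu$. By i and ii, it is the limit of the mollified solutions started from $u_s$. Its shape is therefore a function of the shape of $u_s$ and of the noise increments after time $s$, and this function does not depend on $s$. This gives the Markov property.

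Finally, work on the product of $(C([0,1];\mathbb R^d),\nu)$ and the probability space of the noise. Choose a subsequence along which $u^{\varepsilon_n}\to u$ almost surely. By Fubini's theorem, for $\nu$-almost every datum the limit is adapted to $W$ and satisfies the equation. It is also admissible, since only countably many moments need to be checked. Uniqueness is given by Theorem 2.5, and $\nu$ is equivalent to $\mathbb W$. ∎

## Appendix A. Some useful lemmas

In this appendix, $B$ is a Brownian motion in $\mathbb R^d$ indexed by $[0,1]$.

**Lemma A.1.** *For all $\eta>0$ and $p<\infty$, $\|m_N(B)\|_{L^p_\Omega}\lesssim N^\eta$.*

*Proof.* Let $f(z)=\int_0^1\rho_N(z-B_y)\,dy$. Then
$$\sup_z\mathbb Ef(z)\lesssim\int_0^1\big(N^d\wedge y^{-d/2}\big)\,dy\lesssim\log(2N).$$
For integer $p$, order the times and use the Markov property, as in Kac's moment formula. This gives
$$\mathbb Ef(z)^p\le p!\,(C\log2N)^{p-1}\,\mathbb Ef(z).$$
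By (1.5), $f(z')\ge f(z)/16$ when $|z-z'|\le1/N$. Hence $m_N(B)^p\lesssim N^d\int f^p$. Since $\int f\lesssim1$, we obtain $\|m_N(B)\|_{L^p_\Omega}\lesssim N^{d/p}\log(2N)$. Take $p$ large. ∎

The next lemma is Varadhan's renormalization [20]. We include a proof valid for all our mollifiers, based on the classical dyadic decomposition used in [19].

**Lemma A.2.** *The densities $d\nu_\varepsilon/d\mathbb W$ are bounded in $L^2(\mathbb W)$. They converge there to a strictly positive limit that does not depend on $\varphi$.*

*Proof.* Up to a null set, the triangle $\{x<y\}$ is the disjoint union of the squares
$$[2jb,(2j+1)b]\times[(2j+1)b,(2j+2)b],\qquad b=2^{-n},\quad n\ge1,\quad0\le j<2^{n-1}.$$
For fixed $n$, the integrals of $\delta_\varepsilon(B_y-B_x)$ over these squares are independent copies of
$$Y_\varepsilon=\int_0^b\!\!\int_0^b\delta_\varepsilon(B_x+B'_y)\,dx\,dy,$$
where $B'$ is an independent Brownian motion.

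By Fourier inversion, $\mathbb EY_\varepsilon^2=(2\pi)^{-2d}\iint\hat\delta_\varepsilon(\xi)\hat\delta_\varepsilon(\xi')\,\Phi(\xi,\xi')^2\,d\xi\,d\xi'$, where
$$0\le\Phi(\xi,\xi')=\int_0^b\!\!\int_0^b\mathbb Ee^{i\xi\cdot B_x+i\xi'\cdot B_{x'}}\,dx\,dx'\lesssim\frac{b^2}{1+b|\xi+\xi'|^2}\Big(\frac1{1+b|\xi|^2}+\frac1{1+b|\xi'|^2}\Big).$$
Thus $\iint\Phi^2\lesssim b^{4-d}\le b^2$, and so $\mathbb EY_\varepsilon^2\lesssim b^2$. Apply the same formula to the difference of two mollifiers. By dominated convergence, $Y_\varepsilon$ has an $L^2$ limit that does not depend on $\varphi$.

Let $S_n$ be the centred sum over the squares of level $n$. Then $\mathbb ES_n^2\lesssim2^{-n}$. Hence $\bar L_\varepsilon:=L_\varepsilon-\mathbb EL_\varepsilon=2\sum_nS_n$ converges in $L^2$.

We have $Y_\varepsilon\ge0$, and $e^{-y}\le1-y+y^2/2$ for $y\ge0$. By independence, $\mathbb Ee^{-\lambda S_n}\le e^{C\lambda^22^{-n}}$ for every $\lambda>0$. Hölder's inequality with weights proportional to $2^{-n/2}$ then gives
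$$\sup_\varepsilon\mathbb Ee^{-\lambda\bar L_\varepsilon}\le e^{C'\lambda^2}.$$
So $e^{-g\bar L_\varepsilon}$ is bounded and convergent in every $L^p$, with a strictly positive limit. Its mean is at least $1$ by Jensen's inequality, and the lemma follows. ∎

## References

1. S. Albeverio, Y.-Z. Hu, M. Röckner, X. Y. Zhou. Stochastic quantization of the two-dimensional polymer measure. *Appl. Math. Optim.* 40 (1999).
2. S. Albeverio, S. Kusuoka, S. Liang, M. Nakashima. Stochastic quantization of the three-dimensional polymer measure via the Dirichlet form method. Preprint, 2023.
3. L. Anzeletti, O. Butkovsky, M. Gerencsér, A. Shaposhnikov. Uniqueness for stochastic differential equations in Hilbert spaces with irregular drift. arXiv:2512.25003.
4. S. Athreya, O. Butkovsky, K. Lê, L. Mytnik. Well-posedness of stochastic heat equation with distributional drift and skew stochastic heat equation. *Comm. Pure Appl. Math.* 77 (2024).
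5. J. Bourgain. Periodic nonlinear Schrödinger equation and invariant measures. *Comm. Math. Phys.* 166 (1994).
6. O. Butkovsky, L. Mytnik. Weak uniqueness for singular stochastic equations. arXiv:2405.13780.
7. R. Catellier, M. Gubinelli. Averaging along irregular curves and regularisation of ODEs. *Stochastic Process. Appl.* 126 (2016).
8. G. Da Prato, A. Debussche. Strong solutions to the stochastic quantization equations. *Ann. Probab.* 31 (2003).
9. G. Da Prato, F. Flandoli, E. Priola, M. Röckner. Strong uniqueness for stochastic evolution equations in Hilbert spaces perturbed by a bounded measurable drift. *Ann. Probab.* 41 (2013).
10. G. Da Prato, J. Zabczyk. *Ergodicity for Infinite Dimensional Systems*. Cambridge University Press, 1996.
11. A. Debussche, M. Romito. Existence of densities for the 3D Navier–Stokes equations driven by Gaussian noise. *Probab. Theory Related Fields* 158 (2014).
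12. M. Doi, S. F. Edwards. *The Theory of Polymer Dynamics*. Oxford University Press, 1986.
13. S. F. Edwards. The statistical mechanics of polymers with excluded volume. *Proc. Phys. Soc.* 85 (1965).
14. T. Funaki. Random motion of strings and related stochastic evolution equations. *Nagoya Math. J.* 89 (1983).
15. L. Galeati, F. A. Harang, A. Mayorcas. Distribution dependent SDEs driven by additive fractional Brownian motion. arXiv preprint, May 2021.
16. I. Gyöngy, É. Pardoux. On the regularization effect of space-time white noise on quasi-linear parabolic partial differential equations. *Probab. Theory Related Fields* 97 (1993).
17. E. Hess-Childs, K. Rowan. Sharp pathwise nonuniqueness for additive SDEs. arXiv:2604.23883.
18. K. Lê. A stochastic sewing lemma and applications. *Electron. J. Probab.* 25 (2020).
19. J.-F. Le Gall. Sur le temps local d'intersection du mouvement brownien plan et la méthode de renormalisation de Varadhan. *Séminaire de Probabilités XIX*, Springer, 1985.
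20. S. R. S. Varadhan. Appendix to "Euclidean quantum field theory" by K. Symanzik. In *Local Quantum Theory*, Academic Press, 1969.
21. J. Westwater. On Edwards' model for long polymer chains. *Comm. Math. Phys.* 72 (1980).
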